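\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\qb}[2]{\binom{#1}{#2}_{\!q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sharp bounds on non-simple closed geodesics]{Sharp bounds on the number of closed geodesics of bounded length and self-intersection number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to bounded factors and for all $L$ and $K$, how many closed geodesics on a closed hyperbolic surface have length at most $L$ and at most $K$ self-intersections. The growth in $L$ changes from exponential to polynomial at $L=\pi\sqrt{2|\chi|K}$. We also get an upper bound with the same exponent on every compact negatively curved surface. The main tool is a product formula that counts the multicurves on a train track by self-intersection number.
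\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact, connected, oriented surface of genus $g$ with $n$ boundary components and Euler characteristic $\chi<0$. Give it a negatively curved metric $X$ with geodesic boundary. Sapir \cite[Question 1]{Sap} asked for the best bounds on the number of closed geodesics when both length and self-intersection number are restricted. We answer this question, up to multiplicative constants, for closed hyperbolic surfaces. The upper bound comes from an exact count on train tracks. The lower bound comes from varying the hyperbolic metric.

\subsection{Statement of results}
Closed geodesics are primitive and unoriented. Write $l_X(\gamma)$ for the length of $\gamma$ and $i(\gamma)$ for its self-intersection number, with each double point counted once. Set
\[
\G^c(L,K)=\{\gamma \mid l_X(\gamma)\le L,\ i(\gamma)\le K\},
\qquad \lambda_K=\pi\sqrt{2|\chi|K}.
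\]
We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that depends only on $X$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\begin{theorem}\label{thm:main}
Let $X$ be a hyperbolic metric on a closed surface of genus $g$. For all $K\ge1$ and all $L$ at least the length of the systole,
\[
\#\G^c(L,K)\asymp
\begin{cases}
\dfrac{e^{L}}{L} & \text{if } L\le\lambda_K,\\[3mm]
\dfrac{e^{\lambda_K}}{\lambda_K}\left(1+\dfrac{L^2-\lambda_K^2}{\lambda_K}\right)^{3g-3} & \text{if } L\ge\lambda_K.
\end{cases}
\]
\end{theorem}

\begin{cor}\label{cor:main}
Let $S$ be closed.
\begin{enumerate}
\item For every negatively curved metric $X$ there is a constant $C$ such that
\[
\#\G^c(L,K)\asymp L^{6g-6}\,K^{1-3g/2}\,e^{\lambda_K}\qquad\text{for } K\ge1,\ L\ge C\sqrt K.
\]
\item If $X$ is hyperbolic and $\varepsilon>0$, then
\[
\lim_{L\to\infty}\frac1L\log\#\G^c(L,\varepsilon L^2)=\min\big\{1,\pi\sqrt{2|\chi|\varepsilon}\big\}.
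\]
\item For $K\ge2$, the number of mapping class group orbits of closed geodesics with at most $K$ self-intersections is $\exp(\lambda_K+O(\log K))$.
\end{enumerate}
\end{cor}

The next theorem allows boundary. A \emph{multicurve} is a finite multiset of closed geodesics, and its self-intersection number includes the crossings between components. Let $\M(L,K)$ be the set of multicurves of length at most $L$, with at most $K$ self-intersections, and with no component in $\partial S$. Thus $\#\G^c(L,K)\le n+\#\M(L,K)$.

\begin{theorem}\label{thm:general}
For every $S$ and $X$ as above, and all $L\ge0$ and $K\ge1$,
\[
\#\M(L,K)\lesssim(1+L)^{6g-6+2n}\,K^{-(3|\chi|+1)/4}\,e^{\lambda_K}.
\]
If $n\ge1$, the reverse inequality holds for $L\ge CK$, where $C$ depends only on $X$.
\end{theorem}

When $S$ has boundary, we do not prove a matching lower bound for connected curves. In variable curvature, we do not determine the order of magnitude for $L<C\sqrt K$.

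\subsection{Previous results}
A closed hyperbolic surface has $\sim e^L/2L$ unoriented closed geodesics of length at most $L$ \cite{Hub}. For fixed $K$, Mirzakhani showed that $\#\G^c(L,K)$ is asymptotic to a multiple of $L^{6g-6}$ \cite{Mir08,Mir16}. For varying $K$, Sapir proved the upper bound $(c_XL)^{c_S\sqrt K}$ \cite{Sap}, and a lower bound of order $(L/\sqrt K)^{6g-6+2n}2^{\sqrt{K/12}}$ \cite{Sap2}. Torkaman \cite{Tor} bounded the exponential growth rate of $\#\G^c(L,\varepsilon L^2)$ by $C\sqrt\varepsilon\log(1/\varepsilon)$.

The best previous upper bound that we know is due to Parlier \cite{Par}. By encoding multicurves as tuples of partitions, he obtained
\[
(CL+4)^{12|\chi|}e^{2\pi\sqrt{|\chi|K}}\qquad\text{and}\qquad
(CL+4)^{12(|\chi|+1)}e^{2\pi\sqrt{(|\chi|+1)K}}
\]
for hyperbolic surfaces with and without boundary, respectively. He asked whether the growth rate for $K=\varepsilon L^2$, divided by $\sqrt\varepsilon$, tends to $\pi\sqrt{2|\chi|}$ as $\varepsilon\to0$. Corollary~\ref{cor:main}(2) and Theorem~\ref{thm:general} show that it does on closed surfaces. (He counts oriented multicurves with distinct components. The orientations contribute a factor $e^{o(L)}$.)

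The lower bound $\pi\sqrt{2|\chi|}$ on the exponent was already known. It comes from Lalley's theorem that a typical geodesic of length $L$ has about $L^2/(2\pi^2|\chi|)$ self-intersections \cite{Lal}. Aougab and Souto \cite{AS} used that theorem to count mapping class group orbits, and placed the coefficient of $\sqrt K$ in the exponent between $\pi\sqrt{|\chi|}$ and $4\sqrt{2|\chi|}$. Their lower bound is computed with the bilinear intersection form, which counts double points twice. In our convention it reads $\pi\sqrt{2|\chi|}$, so Corollary~\ref{cor:main}(3) shows that it is the true rate.

Erlandsson and Souto \cite{ES} proved that a train track carries boundedly many multicurves with given weights and a given number $K$ of self-intersections. For $K=1$ and $K=2$ they found that such multicurves asymptotically outnumber the simple ones by factors of $3|\chi|$ and $\frac92|\chi|(|\chi|+1)$. These are the coefficients of $q$ and $q^2$ in $\prod_{j\ge1}(1-q^j)^{-3|\chi|}$, the series produced by Theorem~\ref{thm:product} below.

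\section{Strategy of the proof}

Throughout, $d=3|\chi|$. For a closed surface this is $6g-6$. The letters $c$ and $C$ denote positive constants that may change from line to line. We use the notation
\[
(q)_m=\prod_{j=1}^m(1-q^j),\qquad [m]=\frac{1-q^m}{1-q},\qquad \qb ma=\frac{(q)_m}{(q)_a(q)_{m-a}}.
\]
Let $[F]_K$ be the sum of the coefficients of degree at most $K$ in a power series $F$, and let $p_d(K)=[(q)_\infty^{-d}]_K$. Meinardus's theorem \cite[Theorem 6.2]{And} gives
\begin{equation}\label{eq:partitions}
p_d(K)\asymp K^{-(d+1)/4}e^{\pi\sqrt{2dK/3}}=K^{-(d+1)/4}e^{\lambda_K}.
\end{equation}

The proof has five parts.
\begin{itemize}
\item We count the multicurves with given weights on a train track exactly (Theorem~\ref{thm:product}). On the tracks that we use, the answer for large weights is $p_d(K)$.
\item We show that a proportion $O(K^{-1/4})$ of these multicurves are connected (Proposition~\ref{prop:connected}).
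\item After enough Dehn twists, every curve on a closed surface is carried by one fixed track. This gives each curve a coordinate $z(\gamma)$ in a lattice of rank $d$ (Lemma~\ref{lem:coordinates}). The first two parts bound the number of curves with each coordinate.
\item A Gaussian tail estimate bounds the number of coordinates that matter (Lemma~\ref{lem:tails}). This gives the upper bound.
\item Each hyperbolic metric $Y$ in a compact set supplies about $e^{\lambda_K}/\lambda_K$ curves with at most $K$ self-intersections. Metrics more than $C\lambda_K^{-1/2}$ apart supply different curves (Lemma~\ref{lem:families}). This gives the lower bound.
\end{itemize}

\section{Counting multicurves on a train track}

A \emph{track} is a finite graph in which the edge-ends at each vertex, or \emph{switch}, are divided into two sides, each ordered from left to right. We draw the sides as the top and the bottom of the switch. A train track in an oriented surface has this structure, and every track thickens to an oriented surface. So a traveller on a track has a well-defined left and right.

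A \emph{train path} crosses each switch that it meets from one side to the other. A \emph{curve} on a track is a primitive closed train path, up to rotation and reversal. A \emph{multicurve} is a finite multiset of curves. Its \emph{weights} are the numbers $w_b$ of times that it uses each edge $b$. They satisfy the switch conditions: the two sides of a switch $s$ have the same total weight $w_s$. We discard edges and switches of weight zero.

Take two distinct visits of a multicurve $\Gamma$ to the same switch. Orient them alike, and follow them in both directions for as long as they use the same edges. By primitivity they separate in both directions, unless they are corresponding visits of two copies of one curve. When they separate, we call the resulting unordered pair of subpaths a \emph{contact}. It may consist of the switch alone. A contact is a \emph{crossing} if the strand that arrives from the left leaves to the right; these are the linked pairs of Cohen and Lustig \cite{CL}. Let $i(\Gamma)$ be the number of crossings, and set
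\[
Z_w(q)=\sum_{\Gamma\text{ with weights }w}q^{i(\Gamma)}.
\]

\begin{theorem}\label{thm:product}
For every track, and all non-negative integer weights satisfying the switch conditions,
\[
Z_w(q)=\frac{\prod_s(q)_{w_s}}{\prod_b(q)_{w_b}}.
\]
\end{theorem}

For an orientable track with one switch and $q=1$, this is the count of multisets of primitive necklaces given by the Gessel--Reutenauer bijection \cite{GR}.

We use two operations. The first is \emph{combing}: we move some consecutive ends on one side of $s$ to a new switch, joined to $s$ by one new edge. This does not change the multicurves or their crossings.

The second is \emph{first return} to a set $V$ of switches. Cutting $\Gamma$ at its visits to $V$ gives a multiset $D$ of unoriented paths, and of closed curves that avoid $V$. Let $\tau_D$ be the track with switches $V$ and with one edge for each distinct path in $D$, weighted by its multiplicity. Two distinct oriented paths that leave the same side of a switch must diverge, because neither meets $V$ in its interior. We order them by which one goes left. Write $Z_D$ for the generating function of the weighted track $\tau_D$.

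\begin{lem}\label{lem:return}
The multicurves $\Gamma$ that give rise to $D$ correspond bijectively to the multicurves $\Gamma_D$ on the weighted track $\tau_D$. Moreover, $i(\Gamma)=i(D)+i(\Gamma_D)$, where $i(D)$ counts the crossings that avoid $V$, and depends only on $D$.
\end{lem}
\begin{proof}
A closed train path that meets $V$ factors uniquely into paths between consecutive visits, and this factorization preserves primitivity. That gives the bijection. A contact that avoids $V$ lies inside pieces of $D$, together with the edges on which its strands arrive and leave. So it is determined by $D$. The other contacts correspond to the contacts of $\Gamma_D$. By our choice of order, their strands arrive and leave on the same sides in both tracks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We induct on $\sum_sw_s^2$. If every switch has one end on each side, the track is a union of circles, and both sides of the formula equal $1$.

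Otherwise, some switch $s$ has at least two ends on top. Let $m=w_s$, and let $a$ be the weight of the leftmost top end. Comb this end to a new switch $s_1$, and all the other top ends to a new switch $s_2$. These have weights $a$ and $m-a$. Now take the first return to all switches except $s$.

Let $m_1,\dots,m_r$ be the weights of the bottom ends of $s$, from left to right. Suppose that $x_j$ strands go from the $j$th end to $s_1$, so that $\sum x_j=a$. Consider an edge $b$ whose two ends $j,j'$ are both on the bottom of $s$. Its strands are of four types, according to where they go at the two ends. Let $y_b$ of them go to $s_1$ at both ends. The four multiplicities are then
\[
y_b,\qquad x_j-y_b,\qquad x_{j'}-y_b,\qquad u_b=w_b-x_j-x_{j'}+y_b .
\]
The possible multisets $D$ correspond exactly to the choices of the $x_j$ and $y_b$ that make all multiplicities non-negative.

A contact that avoids $V$ consists either of $s$ alone, or of one such edge $b$. A traveller along $b$ passes through $s$ first downward and then upward. So $s_1$ is first on the traveller's right and then on the left. Hence two strands cross along $b$ exactly when one goes to $s_1$ at both ends and the other goes to $s_2$ at both ends. Therefore
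\begin{equation}\label{eq:iD}
i(D)=\sum_{j<j'}(m_j-x_j)x_{j'}+\sum_by_bu_b .
\end{equation}
The $q$-Vandermonde identity gives
\[
\sum_{y_b}\frac{q^{y_bu_b}}{(q)_{y_b}(q)_{x_j-y_b}(q)_{x_{j'}-y_b}(q)_{u_b}}
=\frac1{(q)_{w_b}}\qb{w_b}{x_j}\qb{w_b}{x_{j'}}
\]
and
\[
\sum_{x_1+\dots+x_r=a}q^{\sum_{j<j'}(m_j-x_j)x_{j'}}\prod_j\qb{m_j}{x_j}=\qb ma .
\]
Together these show that
\begin{equation}\label{eq:split}
\sum_D\frac{q^{i(D)}}{\prod_e(q)_{w_e}}=\qb ma\frac1{\prod_b(q)_{w_b}} .
\end{equation}
Here $e$ runs over the distinct paths of $D$ through $s$, and $b$ runs over the edges with at least one end on the bottom of $s$.

By Lemma~\ref{lem:return}, $Z_w=\sum_Dq^{i(D)}Z_D$. The induction hypothesis applies to each $Z_D$. Since $(q)_a(q)_{m-a}\qb ma=(q)_m$, the theorem follows from \eqref{eq:split}.
\end{proof}

\section{Counting connected curves on a train track}

\begin{prop}\label{prop:connected}
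There is an absolute constant $C$ with the following property. Let $N\ge1$ be an integer, and suppose that some switch has weight greater than $N$. Then the number of curves $\gamma$ with weights $w$ and $i(\gamma)\le K$ is at most
\[
CN^{-1/2}\,[Z_w]_{K+3N}+Ce^{-N^{1/10}}e^{K/N}Z_w(e^{-1/N}).
\]
\end{prop}

We expose the multicurve in stages, and record the cost of not closing up a component too early. This is in the spirit of the sequential exposure of Mallows permutations in \cite{GP}.

\subsection{Removing one edge at a time}
A \emph{state} is a weighted track with one switch, whose weight we call $m$. An edge is a \emph{top} edge if both of its ends are on top, a \emph{bottom} edge if both are on the bottom, and a \emph{through} edge otherwise. Let $k$ be the total weight of the bottom edges. This is also the total weight of the top edges. The edge weights add up to $m$, so by Theorem~\ref{thm:product} the generating function of a state is a $q$-multinomial coefficient.

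Begin by taking the first return to a switch of weight greater than $N$. Then repeat the following step for as long as $m>N^{3/5}$. Let $A$ be the edge that contains the leftmost top end, and let $a$ be its weight. Comb the other top ends to a new switch, and take the first return to that switch. The new state has weight $m-a$. There are two kinds of step.
\begin{itemize}
\item In a \emph{through step}, $A$ is a through edge. The only closed curves that can appear in $D$ are copies of the loop $A$. Each strand of a bottom edge extends to exactly one strand of a new bottom edge, and all of the latter arise in this way. So $k$ is unchanged.
\item In a \emph{top step}, $A$ is a top edge, so $a\le m/2$. No closed curve appears. The multisets $D$ are those in the proof of Theorem~\ref{thm:product}, with each path to $s_1$ continued along $A$. The new value of $k$ is $k'=\sum_bu_b$.
\end{itemize}

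The \emph{history} $h$ of a multicurve is the list of all the multisets $D$ produced. Let $i(h)$ be the sum of the $i(D)$. Let $m_h$, $k_h$ and $Z_h$ refer to the final state. The multicurves with history $h$ have generating function $q^{i(h)}Z_h$.

Call $h$ \emph{open} if it contains no closed curve. The history of a connected curve is open. Indeed, a closed curve produced by a step would be the whole curve, and this would force $m=1$ before that step.

Define
\[
W_h=\prod_{\substack{\text{through steps}\\ m-a\le N}}\frac{\min\{m,N\}}{m-a},
\qquad
U_h=\prod_{\substack{\text{top steps}\\ m\le N}}\frac m{m-a},
\]
where $W_h$ is defined only for open $h$. If the step that first brings $m$ to $N$ or below is a top step, then it leaves $m>N/2$. So the products telescope to give
\begin{equation}\label{eq:WU}
W_hU_h\ge\frac N{2m_h}.
\end{equation}

\subsection{Through steps}
Write $F\preceq G$ if $[F]_j\le[G]_j$ for every $j$. This order is preserved by sums, and by multiplication by polynomials with non-negative coefficients.

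\begin{claim}\label{cla:through}
$\displaystyle\sum_{h\text{ open}}W_h\,q^{i(h)+2N}Z_h\preceq Z_w$.
\end{claim}
\begin{proof}
Consider a through step with $a<m$. The current state has generating function $Z=R\qb ma$, where $R$ is the $q$-multinomial coefficient of the other edge weights. Let $\sigma\le m-a$ be the total weight of the bottom ends to the left of the bottom end of $A$.

A strand that leaves the loop $A$ upward does so to the right. So it crosses the loop exactly when it arrived from the left. Deleting one copy of the loop therefore removes exactly $\sigma$ crossings. Thus the multicurves with no such copy have generating function
\[
Z^0=R\left(\qb ma-q^\sigma\qb{m-1}{a-1}\right)
\preceq R\left(\qb ma-q^{m-a}\qb{m-1}{a-1}\right)=R\qb{m-1}a .
\]

The polynomial $\qb{m-1}a$ counts binary words of length $m-1$ with $a$ ones, by their number of inversions. Inserting a zero in any of the $m$ positions adds at most $a$ inversions. Each word of length $m$ with $a$ ones is produced $m-a$ times. Hence
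\begin{equation}\label{eq:step1}
\frac m{m-a}\,q^aZ^0\preceq Z .
\end{equation}
If $m\ge N$, then $Nq^N\preceq[m]$, and $[m]\qb{m-1}a=[m-a]\qb ma\preceq(m-a)\qb ma$. In that case we also have
\begin{equation}\label{eq:step2}
\frac N{m-a}\,q^NZ^0\preceq Z .
\end{equation}

Now work backward from the final states. Use \eqref{eq:step1} at through steps with $m\le N$, and \eqref{eq:step2} at a through step with $m-a\le N<m$. At all other stages, just discard the multisets $D$ that contain a closed curve. Along any history, the powers of $q$ that are introduced add up to at most $2N$.
\end{proof}

\subsection{Top steps}
For the next two claims, set $q=e^{-1/N}$, and give each multicurve $\Gamma$ with weights $w$ the probability $q^{i(\Gamma)}/Z_w(q)$. By Lemma~\ref{lem:return}, conditioning on the first few steps leaves a law of the same form on the current state.

\begin{claim}\label{cla:top}
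There is an absolute constant $C_0$ such that $U_h^2(k_h+1)\le C_0N$ with probability at least $1-e^{-N^{1/10}}$.
\end{claim}
\begin{proof}
Let $p=\lceil N^{1/10}\rceil$. In a top step, the probability of $D$ is proportional to its term in \eqref{eq:split}. That identity holds for arbitrary weights on the edges that meet the bottom of the switch.

Choose integers $0\le p_b\le w_b$, one for each bottom edge, with $\sum p_b=p$. Suppose that $u_b\ge p_b$ for all $b$, and lower both $u_b$ and $w_b$ by $p_b$. This is a bijection onto the multisets $D$ for the lowered weights. It replaces $m$ by $m-2p$, and by \eqref{eq:iD} it does not increase $i(D)$. Applying \eqref{eq:split} to both systems of weights, we get
\[
\E\prod_b\frac{(q)_{u_b}}{(q)_{u_b-p_b}}\le
\prod_b\frac{(q)_{w_b}}{(q)_{w_b-p_b}}\cdot\qb{m-2p}a\Big/\qb ma ,
\]
where a factor with $u_b<p_b$ is zero. The ratio of binomial coefficients is at most
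\[
\left(\frac{[m-a]}{[m]}\right)^{2p}\le\left(\frac{m-a}m\,e^{a/N}\right)^{2p}.
\]
The function $x/(1-q^x)$ is increasing, and $u_b\le w_b$. So the inequality for the expectation persists when the two products are replaced by $\prod\binom{u_b}{p_b}$ and $\prod\binom{w_b}{p_b}$. Summing over the $p_b$ gives
\[
\E\binom{k'}p\le\binom kp\left(\frac{m-a}m\,e^{a/N}\right)^{2p}.
\]

Let $U$ be the product defining $U_h$, taken over the steps made so far. We have shown that $U^{2p}\binom kpe^{2pm/N}$ is a supermartingale from the first time that $m\le N$. Its initial value is at most $e^{2p}N^p/p!$. If $k\ge2p$, then $\binom kp\ge(k/2)^p/p!$. By Markov's inequality, the event that $k_h\ge2p$ and $U_h^2k_h>2e^3N$ has probability at most $e^{-p}$.

Finally, every top step ends with $m>N^{3/5}/2$, so $U_h\le2N^{2/5}$. If $k_h<2p$, this gives $U_h^2(k_h+1)\le8pN^{4/5}\le16N$.
\end{proof}

\subsection{The final state}
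The coefficients of $Z_h$ are symmetric about $\mu_h=\frac12\deg Z_h$.

\begin{claim}\label{cla:centre}
The probability that $i(\Gamma)<i(h)+\mu_h-N$ is at most $e^{2-N^{1/10}}$.
\end{claim}
\begin{proof}
Let $\psi(t)=e^{t\mu_h}Z_h(e^{-t})/Z_h(1)$. This is a centered moment generating function, so it is at least $1$. We have $Z_h\prod_b[w_b]!=[m_h]!$, where $[m]!=[1]\cdots[m]$ and $b$ runs over the edges of the final state. After normalization, the right side describes a sum of $m_h$ independent variables with values in $[0,m_h]$. Centered moment generating functions multiply, so Hoeffding's lemma gives $\psi(t)\le e^{t^2m_h^3}$.

Take $t=N^{-9/10}$, so that $\psi(t)\le e$. Given $h$, the probability in the claim is at most $e^{-(t-1/N)N}\psi(t)/\psi(1/N)\le e^{2-N^{1/10}}$.
\end{proof}

\begin{claim}\label{cla:final}
A state with generating function $Z$ has at most $\frac2m\sqrt{k+1}\,Z(1)$ connected curves with its weights.
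\end{claim}
\begin{proof}
Replace each edge $b$ by $w_b$ labelled strands. A bijection from the $m$ top endpoints to the $m$ bottom endpoints glues the strands into closed paths. Let $\theta_k=4^k/\binom{2k}k$, and note that $\theta_k\le2\sqrt{k+1}$. We show by induction on $m$ that $(m-1)!\,\theta_k$ of the bijections give a single closed path.

If $k=0$, these bijections are the cyclic permutations. Otherwise, glue one endpoint of a top strand first. Of the $m$ choices, $2k$ lower $k$ by one, and the others leave it unchanged. The induction follows because $2k\theta_{k-1}+(m-2k)\theta_k=(m-1)\theta_k$.

A curve is primitive and never backtracks, so it has no rotational or reflective symmetry. Hence it arises from exactly $\prod w_b!$ bijections. Since $Z(1)=m!/\prod w_b!$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connected}]
Call $\Gamma$ \emph{good} if $U_h^2(k_h+1)\le C_0N$ and $i(\Gamma)\ge i(h)+\mu_h-N$. A multicurve with $i(\Gamma)\le K$ has probability at least $e^{-K/N}/Z_w(e^{-1/N})$. So by Claims~\ref{cla:top} and~\ref{cla:centre}, the second term in the proposition accounts for the curves that are not good.

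Let $h$ be the history of a good curve with at most $K$ crossings. Then $h$ is open, and $i(h)+\mu_h\le K+N$. By symmetry, $Z_h(1)\le2[q^{i(h)}Z_h]_{K+N}$. By Claim~\ref{cla:final} and \eqref{eq:WU}, the number of curves with history $h$ is at most
\[
\frac{4W_hU_h\sqrt{k_h+1}}N\,Z_h(1)\le CN^{-1/2}\,W_h\,[q^{i(h)}Z_h]_{K+N}.
\]
Sum over $h$, and apply Claim~\ref{cla:through}.
\end{proof}

\section{Reduction to train tracks}

We use two tracks embedded in $S$. Each has $d$ switches and $2d$ edges. For such a track, Theorem~\ref{thm:product} gives
\begin{equation}\label{eq:stable}
[Z_w]_K=p_d(K)\qquad\text{when all weights exceed }K.
\end{equation}
Also, for fixed $0<q<1$, we have $Z_w(q)\to(q)_\infty^{-d}$ as all the weights go to infinity.

The complementary regions of both tracks are discs with three cusps, or collars of $\partial S$. By the usual index argument \cite[\S1.1]{PH}, no disc in the universal cover is bounded by one or two train paths. So lifts of curves are embedded lines, and any two of them meet in a connected set. Two distinct lifts with the same endpoints are invariant under a common translation, so they are disjoint. It follows that two lifts have linked endpoints exactly when they meet in a crossing. Hence the number of crossings of a multicurve on the track is its geometric self-intersection number.

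\subsection{Surfaces with boundary}
\begin{proof}[Proof of Theorem~\ref{thm:general} for $n\ge1$]
Cut $S$ into hexagons along $d$ disjoint arcs. Put a switch on each arc, and join the three switches of each hexagon in pairs. Closed train paths on this track correspond to cyclically reduced loops in the spine dual to the arcs. So every multicurve on $S$ is carried in exactly one way. The solutions of the switch conditions form a lattice of rank $d$, and the total weight of a multicurve is comparable to its length. The boundary curves have no crossings with anything, and together they use every edge once.

Given $\Gamma\in\M(L,K)$, add $r_j$ copies of the $j$th boundary curve, where $K<r_j\le K+L+1$. This gives $\gtrsim(1+L)^n\,\#\M(L,K)$ distinct multicurves. Their weights all exceed $K$, and they have $\lesssim(1+L)^d$ different weight vectors. By \eqref{eq:stable},
\[
\#\M(L,K)\lesssim(1+L)^{d-n}p_d(K).
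\]
Since $d-n=6g-6+2n$, the upper bound follows from \eqref{eq:partitions}.

Now suppose that $L\ge CK$. There are $\gtrsim L^d$ weight vectors with all entries in $(K,cL]$. They lie in $\gtrsim L^{d-n}$ classes modulo the weights of the boundary curves. Choose one vector in each class, and delete the boundary components from its $p_d(K)$ multicurves with at most $K$ crossings. The results are distinct, and they lie in $\M(L,K)$ if $c$ is small.
\end{proof}

\subsection{Closed surfaces}
From now on, $S$ is closed. Any two metrics on $S$ are bi-Lipschitz, so we take $X$ to be hyperbolic.

For disjoint intervals $I$ and $J$ in the circle at infinity, let $[I,J]$ be the indicator function of the geodesics with one endpoint in each. When $I$ and $J$ have disjoint closures, we call the sum of $[I,J]$ over the lifts of $\gamma$ a \emph{box count} of $\gamma$. All the geodesics counted meet a fixed compact set, so a box count is $\lesssim l_X(\gamma)$.

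Fix a pants decomposition $\alpha_1,\dots,\alpha_{3g-3}$ in which each pair of pants has three distinct boundary curves. In each pair of pants, draw three disjoint seams that join the boundary curves in pairs. Four seams end on each $\alpha_j$. Arrange them so that the two from each side are adjacent. Now pull the pants curves together along each seam until they are tangent. Their union becomes a track $\tau$, with one switch for each seam and four edges on each $\alpha_j$. Its complementary regions are triangles.

The coordinates in the next lemma are a version of Dehn--Thurston coordinates for curves that need not be simple.

\begin{lem}\label{lem:coordinates}
There are a product $\Delta$ of Dehn twists about the $\alpha_j$, and an additive map $z$ from multicurves to $\Z^{2d}$, with the following properties.
\begin{enumerate}
\item For each $\Gamma$ and all large $M$, the multicurve $\Delta^M\Gamma$ is carried by $\tau$. Its weight on an edge $b\subset\alpha_j$ is $z_b(\Gamma)+M\,i(\Gamma,\alpha_j)$.
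\item The values of $z$ lie in a subgroup of rank $d$, and $z(\Gamma)$ determines the intersection numbers $i(\Gamma,\alpha_j)$.
\item We have $|z(\Gamma)|\lesssim l_X(\Gamma)$. On the curves that cross some $\alpha_j$, each $z_b$ is a fixed signed sum of four box counts.
\end{enumerate}
\end{lem}
\begin{proof}
The part of $\tau$ that bounds one pair of pants is the track of the previous subsection. So a curve that crosses no $\alpha_j$ is carried by $\tau$, and we let $z$ be its weights. Consider now a curve $\gamma$ that crosses some $\alpha_j$.

(1) A lift $\tilde\gamma$ passes through a sequence of lifted pairs of pants. Orient the boundary lines of each such piece $Q$ so that $Q$ is on their left. The lift enters and leaves $Q$ through two different lines. Its \emph{path in $Q$} is the unique bi-infinite train path in $Q$ that joins the forward ends of these lines. It consists of a maximal ray in each of the two lines, and a finite \emph{middle part} between them.

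Orient each $\alpha_j$, and suppose that $\tilde\gamma$ crosses a lift $\tilde\alpha$. The path on the left of $\tilde\alpha$ ends in a ray $[x,\infty)\subset\tilde\alpha$, and the path on the right ends in a ray $(-\infty,y]$. The curve $\gamma$ is homotopic to the concatenation of the middle parts and the segments from $x$ to $y$. Let $z_b(\gamma)$ be the number of times that this loop uses $b$, where a segment with $y<x$ is counted negatively.

If $x<y$ at every crossing, then the loop is a train path with weights $z(\gamma)$. A Dehn twist about $\alpha_j$ in the appropriate direction keeps the middle parts, and increases $y-x$ by one full turn at every crossing with $\alpha_j$. Let $\Delta$ be the product of these twists. This proves (1).

(2) By (1), $z(\Gamma)$ satisfies the $d$ switch conditions. A linear relation among these conditions would orient the connected track $\tau$. This is impossible, because $\tau$ has a complementary triangle. So the solutions have rank $2d-d=d$.

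As we go around $\alpha_j$, let $b$ be the edge from a left seam to a right seam, and let $b'$ be the edge from a right seam to a left seam. Middle parts use $b$ and $b'$ equally often, and so do curves that lie in one pair of pants. Each $x$ is at a left seam, and each $y$ is at a right seam. So each signed segment uses $b$ once more than $b'$. Hence $z_b(\Gamma)-z_{b'}(\Gamma)=i(\Gamma,\alpha_j)$.

(3) Fix a lift $\tilde b\subset\tilde\alpha$ of an arbitrary edge $b$. Let $Q$ and $Q'$ be the pieces on the left and right of $\tilde\alpha$. Let $I$ and $J$ be the open intervals at infinity on those sides, both ordered in the direction of $\tilde\alpha$. Set $F(\tilde\gamma)=1$ if $\tilde\gamma$ passes through $Q$ and its path there contains $\tilde b$, and $F(\tilde\gamma)=0$ otherwise. Define $F'$ in the same way, using $Q'$. The signed segment from $x$ to $y$ is $1_{[x,\infty)}+1_{(-\infty,y]}-1$. So $z_b(\gamma)$ is the sum of $F+F'-[I,J]$ over the lifts of $\gamma$.

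A path in $Q$ contains $\tilde b$ exactly when it crosses the two seams of $Q$ that leave $\tilde\alpha$ just before and just after $\tilde b$. An endpoint $\xi$ of $\tilde\gamma$ determines the boundary line of $Q$ that cuts it off, and hence one end of the path. That end lies before the first seam exactly when $\xi$ is in a certain initial subinterval $I^-\subset I$. It lies beyond the second seam exactly when $\xi\in I^+\cup J$, where $I^+\subset I$ is a final subinterval. The intervals $I^-$ and $I^+$ have disjoint closures, because the boundary line at the far end of the second seam cuts off an interval between them.

Thus $F=[I^-,I^+]+[I^-,J]$. Likewise $F'=[J^-,J^+]+[I,J^+]$, for an initial subinterval $J^-$ and a final subinterval $J^+$ of $J$. Therefore
\[
F+F'-[I,J]=[I^-,I^+]+[J^-,J^+]+[I^-,J^+]-[I\setminus I^-,J\setminus J^+].
\]
In each term on the right, the two intervals have disjoint closures. This proves (3).
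\end{proof}

Call a multicurve \emph{transverse} if it crosses every $\alpha_j$.

\begin{prop}\label{prop:fibre}
Fix $z$ and $K\ge1$. There are at most $p_d(K)$ transverse multicurves with $z(\Gamma)=z$ and $i(\Gamma)\le K$. The number of them that are connected is
\[
\lesssim\lambda_K^{-d/2-1}e^{\lambda_K}.
\]
\end{prop}
\begin{proof}
Take any finite set of these multicurves. By Lemma~\ref{lem:coordinates}, for large $M$ their images under $\Delta^M$ are carried by $\tau$ with a common weight vector $w$. All of its entries go to infinity with $M$. So the first statement follows from \eqref{eq:stable}.

For the second, apply Proposition~\ref{prop:connected} with $N=\lceil\pi^{-1}\sqrt{6K/d}\,\rceil\asymp\lambda_K$, and let $M\to\infty$. The first term becomes $CN^{-1/2}p_d(K+3N)$. By \eqref{eq:partitions}, this has the stated order. For $q=e^{-1/N}$ we have
\[
-\log(q)_\infty=\sum_{r\ge1}\frac1{r(e^{r/N}-1)}\le\frac{\pi^2N}6 .
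\]
So the second term becomes at most $Ce^{-N^{1/10}}e^{K/N+d\pi^2N/6}\lesssim e^{-N^{1/10}}e^{\lambda_K}$, which is of smaller order.
\end{proof}

Take a second pants decomposition, the image of the first under a high power of a pseudo-Anosov map. Then any curve of the first and any curve of the second together fill $S$. So every non-empty multicurve is transverse to at least one of the two decompositions. For upper bounds, it is therefore enough to count transverse multicurves.

\begin{proof}[Proof of Theorem~\ref{thm:general} for $n=0$]
By Lemma~\ref{lem:coordinates}, the map $z$ takes $\lesssim(1+L)^d$ values on $\M(L,K)$. Apply Proposition~\ref{prop:fibre} and \eqref{eq:partitions}.
\end{proof}

\section{Bounding the spread of the coordinates}

In this section and the next, all constants are uniform as the hyperbolic metric varies in a compact subset of Teichm\"uller space.

Let $\nu$ be the Liouville probability measure on $T^1X$. Let $\varphi_t$ be the geodesic flow, and let $h_s$ and $h^-_s$ be the unstable and stable horocycle flows, so that $\varphi_th_s=h_{e^ts}\varphi_t$. We use the effective equidistribution of horocycles \cite[Theorem 2]{Bur}. There is a $\delta\in(0,1]$ such that, for all $v$, all $R\ge1$, and all Lipschitz functions $\Phi$,
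\begin{equation}\label{eq:horocycle}
\left|\frac1R\int_0^R\Phi(h_sv)\,ds-\int\Phi\,d\nu\right|\le CR^{-\delta}\|\Phi\|_{\mathrm{Lip}} .
\end{equation}
Burger uses a Sobolev norm, with an exponent governed by the first eigenvalue of $X$. The Lipschitz version follows by mollifying $\Phi$ and decreasing $\delta$.

Call a bounded function $f$ on $T^1X$, or on $T^1X\times T^1X$, \emph{tame} if the following holds. For each $\epsilon\in(0,1)$ there are functions $f^-\le f\le f^+$, bounded by $C$ and $(C/\epsilon)$-Lipschitz, with $\int(f^+-f^-)\le C\epsilon$. Sums and products of tame functions are tame.

Every box count has the form $\int_\gamma f$ for a tame function $f$. To see this, take a smooth, compactly supported function on the unit tangent bundle of the plane, with integral $1$ along every geodesic between $I$ and $J$. Multiply it by $[I,J]$, and sum over the deck group. To get $f^\pm$, approximate the indicator functions of $I$ and $J$ by piecewise linear functions.

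If $\Psi$ is tame on $T^1X\times T^1X$, then
\begin{equation}\label{eq:mixing}
\int\Psi(v,\varphi_tv)\,d\nu(v)=\iint\Psi\,d\nu\,d\nu+O(e^{-ct}),\qquad t\ge0 .
\end{equation}
Indeed, suppose first that $\Psi$ is Lipschitz. By the invariance of $\nu$, we may replace $v$ by $h_sv$ and average over $0\le s\le e^{-t/2}$. Freeze the first argument at $v$, and apply \eqref{eq:horocycle} to the second. The error is $O(e^{-\delta t/2}\|\Psi\|_{\mathrm{Lip}})$. For tame $\Psi$, apply this to $\Psi^\pm$ with $\epsilon=e^{-\delta t/4}$.

\begin{lem}\label{lem:tails}
Let $f$ be tame, with $\int f\,d\nu=0$, and give each closed geodesic an orientation. For all $L\ge1$ and $x\ge0$,
\[
\#\left\{\gamma \ \Big|\ l_X(\gamma)\le L,\ \Big|\int_\gamma f\Big|\ge x\right\}\le C\,\frac{e^L}L\,e^{-cx^2/L}.
\]
\end{lem}
\begin{proof}
Write $S_Tf=\int_0^Tf\circ\varphi_t\,dt$. By \eqref{eq:mixing}, we have $\int(S_Tf)^2d\nu\le CT$. Fix $0<\xi\le1$ and an integer $p\ge6/\delta$. Let $T_0=1/\xi$, and take $f^+$ with $\epsilon=e^{-T_0}\le\xi$. We first show that
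\begin{equation}\label{eq:mgf}
\int\exp(\xi S_Tf^+)\,d\nu\le Ce^{C\xi^2T}.
\end{equation}

Let $\Phi=\exp(p\xi S_{T_0}f^+)$. Its exponent is bounded, and is $Ce^{2T_0}$-Lipschitz. Expanding to second order gives $\int\Phi\,d\nu\le1+C\xi$. Let $\Phi_r=\prod_{j=0}^{r-1}\Phi\circ\varphi_{jpT_0}$.

In the integral of $\Phi_{r+1}$, replace $v$ by $h_sv$ and average over $0\le s\le e^{-(r-1/2)pT_0}$. On this arc, $\Phi_r(h_sv)\le(1+Ce^{-T_0})\Phi_r(v)$. The last factor is averaged over a horocycle of length $e^{pT_0/2}$. By \eqref{eq:horocycle}, its average is at most $\int\Phi\,d\nu+Ce^{-T_0}$. By induction, $\int\Phi_r\,d\nu\le(1+C\xi)^r$. Now
\[
\exp(\xi S_{rpT_0}f^+)=\prod_{j=0}^{p-1}(\Phi_r\circ\varphi_{jT_0})^{1/p}.
\]
So H\"older's inequality, with $r=\lceil T/(pT_0)\rceil$, gives \eqref{eq:mgf}.

Next we pass to closed geodesics. Let $T\ge1$. For each $\gamma$ with $T-1<l_X(\gamma)\le T$, consider the vectors
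\[
v'=h_sh^-_{s'}v,\qquad v\text{ tangent to }\gamma,\quad 0\le s\le e^{-T},\quad 0\le s'\le1 .
\]
Counted with multiplicity, they have measure $\asymp Te^{-T}$. Each $v'$ occurs boundedly often, even when all such $\gamma$ are taken together. This is because the translation along the corresponding lift of $\gamma$ moves a lift $\tilde v'$ to within bounded distance of $\varphi_T\tilde v'$, and boundedly many deck transformations do so.

For $0\le t\le T$, the distance from $\varphi_tv'$ to $\varphi_tv$ is at most $C(e^{-t}+e^{t-T})$. Since $f^+$ is bounded and $Ce^{T_0}$-Lipschitz, this gives $\int_\gamma f\le S_Tf^+(v')+CT_0$. By \eqref{eq:mgf},
\[
\sum_{T-1<l_X(\gamma)\le T}\exp\Big(\xi\int_\gamma f\Big)\le C\,\frac{e^T}T\,e^{C\xi^2T}.
\]
By continuity this also holds for $\xi=0$. Sum over the integers $1\le T\le\lceil L\rceil$, and do the same for $-f$. We may assume that $x\le L\sup|f|$. The lemma then follows by taking $\xi$ to be a small multiple of $x/L$.
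\end{proof}

\section{Upper bound on the size of $\G^c(L,K)$}\label{sec:upper}

Write $\lambda=\lambda_K$. Lemma~\ref{lem:tails} with $f=0$ shows that there are $\lesssim e^L/L$ closed geodesics of length at most $L$. This is the upper bound in Theorem~\ref{thm:main} for $L\le\lambda$.

Suppose that $L=\lambda+u$ with $u\ge0$. As explained above, it is enough to count transverse geodesics. On these, Lemma~\ref{lem:coordinates}(3) gives $z(\gamma)=\int_\gamma f$, where $f$ is a vector of tame functions. Let $\bar z=\int f\,d\nu$, and set $x=A\sqrt{(1+u)L}$ for a large constant $A$.

Discard the geodesics with $l_X(\gamma)\le\lambda$, and those with $|z(\gamma)-l_X(\gamma)\bar z|\ge x$. By Lemma~\ref{lem:tails}, the number discarded is
\[
\lesssim\frac{e^\lambda}\lambda+\frac{e^L}Le^{-cA^2(1+u)}\lesssim\frac{e^\lambda}\lambda .
\]
The others satisfy $|z(\gamma)-\lambda\bar z|\le x+u|\bar z|\lesssim x$. Since $z$ lies in a lattice of rank $d$, it takes $\lesssim x^d$ values on them. Proposition~\ref{prop:fibre} now gives
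\[
\#\G^c(L,K)\lesssim\frac{e^\lambda}\lambda\left(\frac{(1+u)L}\lambda\right)^{d/2}
\asymp\frac{e^\lambda}\lambda\left(1+\frac{L^2-\lambda^2}\lambda\right)^{3g-3}.
\]

\section{Lower bound on the size of $\G^c(L,K)$}

Give Teichm\"uller space the Weil--Petersson metric. Choose $r_0>0$ so that the closed ball of radius $2r_0$ about $X$ is compact, and is disjoint from its translates by mapping classes that do not fix $X$. Let $B$ be the ball of radius $r_0$. As before, $\lambda=\lambda_K$.

\subsection{Typical geodesics of one metric}
For a single metric, the next lemma follows from Lalley's theorem that the self-intersection number of a random closed geodesic fluctuates on the scale of its length \cite{Lal}. We need it uniformly in the metric. We deduce it from a first moment and our upper bound.

\begin{lem}\label{lem:typical}
For all large $K$ and all $Y\in B$, at least $ce^\lambda/\lambda$ closed geodesics satisfy $\lambda-C\le l_Y(\gamma)\le\lambda$ and $i(\gamma)\le K$.
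\end{lem}
\begin{proof}
Let $\kappa=1/(2\pi^2|\chi|)$, so that $K=\kappa\lambda^2$. For $v,v'\in T^1Y$, let $H(v,v')$ count the transverse intersections of the unit geodesic segments that start at $v$ and $v'$. This function is bounded. It is locally constant except where an endpoint of one segment lies on the other, and the $\epsilon$-neighborhood of that set has measure $O(\epsilon)$. So $H$ is tame. By Crofton's formula, its mean is $2/(\pi\operatorname{Area}Y)=2\kappa$. For a large integer $T$, define $\zeta(v)$ by
\[
\sum_{0\le j<j'<T}H(\varphi_jv,\varphi_{j'}v)=\kappa T^2+\zeta(v)\,T .
\]
Then $\zeta\ge-\kappa T$, and \eqref{eq:mixing} gives $\int\zeta\,d\nu=O(1)$.

We now close up the segment of length $T$ that starts at $v$. Fix a compact fundamental domain $\mathcal F$ and a point $o\in\mathcal F$. Lift the segment so that it runs from $\mathcal F$ to a translate $a\mathcal F$. There is a fixed finite set of deck transformations containing an element $e$ for which the axis of $ae$ passes within bounded distance of $o$. Indeed, it is enough that $ao$ and $e^{-1}a^{-1}o$ make a definite angle at $o$. This can be arranged by compactness, because the deck group fixes no point at infinity.

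The element $ae$ has translation length $T+O(1)$. A closed geodesic of length at most $T+C$ has $O(T)$ lifts near $o$, and each $a$ comes from a set of vectors of measure $O(e^{-T})$. So each closed geodesic is the projection of the axis for a set of $v$ of measure $O(Te^{-T})$. In particular, $ae$ is primitive outside a set of measure $O(Te^{-T/2})$. When it is primitive, its geodesic $\gamma(v)$ is homotopic to the segment followed by an arc of bounded length. Hence, for almost every such $v$,
\[
i(\gamma(v))\le\kappa T^2+(\zeta(v)+C)T .
\]

Suppose that $\zeta(v)\le-C-2\kappa u$ with $u\ge0$. Then $u\le T/2$, and $i(\gamma(v))\le\kappa(T-u)^2$. Apply the upper bound of Section~\ref{sec:upper} to $Y$, with length $T+C$ and with $\kappa(T-u)^2$ self-intersections. It shows that
\[
\nu\{\zeta\le-C-2\kappa u\}\lesssim e^{-u}(1+u)^{d/2}+Te^{-T/2}.
\]
So the negative part of $\zeta$ has bounded integral. Since $\int\zeta\,d\nu=O(1)$, so does the positive part. Thus $\zeta\le C$ on a set of measure at least $\frac12$.

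It follows that $\gtrsim e^T/T$ closed geodesics have $|l_Y(\gamma)-T|\le C'$ and $i(\gamma)\le\kappa(T+C')^2$. Take $T=\lfloor\lambda-C'\rfloor$.
\end{proof}

\subsection{Varying the metric}
Write $l_\gamma(Y)=l_Y(\gamma)$. Any two points of Teichm\"uller space are joined by a Weil--Petersson geodesic \cite{Wolp}. Along a geodesic whose tangent vector is given by the quadratic differential $\phi$, Gardiner's formula and Wolf's formula \cite[Theorem 1.1]{Wolf} state that
\[
\dot l_\gamma=\int_\gamma\operatorname{Re}\phi,\qquad
\ddot l_\gamma=\int_\gamma2(2-\Delta_Y)^{-1}|\phi|^2+\int_\gamma\big((U')^2+U^2\big).
\]
Here $\phi$ is evaluated on unit tangent vectors, $\Delta_Y$ is the Laplacian, and $U''-U=-\operatorname{Im}\phi$ along $\gamma$. These formulas hold whether or not $\gamma$ is simple.

The first integrand in $\ddot l_\gamma$ is strictly positive, by the maximum principle. The second integral is at most $\int_\gamma|\phi|^2$. So $l_\gamma$ is convex, and on compact sets we have
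\begin{equation}\label{eq:hessian}
\ddot l_\gamma\asymp l_\gamma
\end{equation}
along unit speed geodesics, uniformly in $\gamma$.

With $C$ as in Lemma~\ref{lem:typical}, and for a large constant $A$, define
\[
\mathcal A_Y=\big\{\gamma \ \big|\ i(\gamma)\le K,\ \ \lambda-C\le l_\gamma(Y)\le\lambda,\ \ |\nabla l_\gamma(Y)|\le A\sqrt\lambda\big\}.
\]
Note that $\mathcal A_{fY}=f\mathcal A_Y$ for every mapping class $f$.

\begin{lem}\label{lem:families}
There are constants $A$ and $A'$ such that the following holds for large $K$, and for $Y$ in any translate of $B$. We have $\#\mathcal A_Y\gtrsim e^\lambda/\lambda$. If $\operatorname{dist}(Y,Y')>A'/\sqrt\lambda$, then $\mathcal A_Y$ and $\mathcal A_{Y'}$ are disjoint.
\end{lem}
\begin{proof}
We may assume that $Y\in B$. The function $\operatorname{Re}\phi$ on $T^1Y$ is smooth and has mean zero. By Lemma~\ref{lem:tails}, the gradient condition excludes $\lesssim e^{-cA^2}e^\lambda/\lambda$ geodesics. For large $A$, the first statement now follows from Lemma~\ref{lem:typical}.

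Suppose that $\gamma\in\mathcal A_Y\cap\mathcal A_{Y'}$. Along the geodesic from $Y$ to $Y'$, the derivative of $l_\gamma$ increases by at most $2A\sqrt\lambda$. By convexity and \eqref{eq:hessian}, it increases by at least $c\lambda\min\{r_0,\operatorname{dist}(Y,Y')\}$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Suppose first that $K$ is large and that $L=\lambda+u$ with $u\ge0$. For $\rho\le r_0$, the ball of radius $\rho$ about $X$ contains $\gtrsim(1+\rho\sqrt\lambda)^d$ points that are more than $A'/\sqrt\lambda$ apart. Let $C_1$ be a large constant.

\emph{Case 1: $L\le C_1\lambda$.} If $u\le1$, then $\mathcal A_X$ is already large enough. Otherwise, let $\rho=c_1\sqrt{u/\lambda}$ for a small constant $c_1$, so that $\rho\le r_0$. If $\operatorname{dist}(X,Y)\le\rho$ and $\gamma\in\mathcal A_Y$, then \eqref{eq:hessian} gives
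\[
l_X(\gamma)\le\lambda+A\sqrt\lambda\,\rho+C\lambda\rho^2\le\lambda+u .
\]
So $\G^c(L,K)$ contains $\gtrsim(1+u)^{d/2}$ disjoint sets $\mathcal A_Y$. Since $u\asymp(L^2-\lambda^2)/\lambda$ in this case, we get the required bound.

\emph{Case 2: $L\ge C_1\lambda$.} Fix a filling closed geodesic $\beta$. For every mapping class $f$ and every curve $\gamma$,
\[
l_X(f\gamma)\lesssim i(f\gamma,\beta)=i(\gamma,f^{-1}\beta)\lesssim l_X(\gamma)\,l_X(f^{-1}\beta).
\]
So if $l_X(f^{-1}\beta)\le cL/\lambda$, then $\mathcal A_{fY}\subset\G^c(L,K)$ for all $Y\in B$. For large $R$, the orbit of $\beta$ contains $\gtrsim R^d$ curves of length at most $R$ (\cite[Lemma 2.2]{Sap}; see also \cite{Mir16}). The stabilizer of $X$ is finite. So if $C_1$ is large, we get $\gtrsim(L/\lambda)^d$ translates of $B$, at distance at least $r_0$ from each other. Each contains $\gtrsim\lambda^{d/2}$ separated points. Therefore
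\[
\#\G^c(L,K)\gtrsim\frac{e^\lambda}\lambda\left(\frac{L^2}\lambda\right)^{d/2},
\]
as required.

For bounded $K$, the simple closed geodesics are enough. Once $L$ is at least the length of the systole, there are $\gtrsim(1+L)^d$ of them \cite{Mir08}. Finally, suppose that $L\le\lambda_K$. If $L\ge\lambda_1$, choose $K'\le K$ with $\lambda_{K'}=L$, and use $\G^c(L,K')\subset\G^c(L,K)$. If $L<\lambda_1$, then the systole alone is enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (2) is immediate from Theorem~\ref{thm:main}. For $L\ge2\lambda_K$, the theorem gives the order $L^{6g-6}\lambda_K^{2-3g}e^{\lambda_K}$. This proves (1), because any metric on $S$ is bi-Lipschitz to a hyperbolic one.

For the lower bound in (3), let $K$ be large, and suppose that $\gamma$ and $f\gamma$ both lie in $\mathcal A_X$. Then $\mathcal A_X$ meets $\mathcal A_{fX}$, so $f$ fixes $X$ by Lemma~\ref{lem:families}. Hence $\mathcal A_X$ meets $\gtrsim e^\lambda/\lambda$ orbits.

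For the upper bound we use \cite{AGPS}. A curve with at most $K$ self-intersections has length $O(\sqrt K)$ in some hyperbolic metric of injectivity radius at least $1/(2\sqrt K)$. Comparing Fenchel--Nielsen coordinates in a Bers pants decomposition shows that this metric is $K^{O(1)}$-bi-Lipschitz to a translate of $X$. So every orbit meets $\G^c(K^{O(1)},K)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
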